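\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\Op}{\operatorname{Op}}
\title{Three-dimensional stability of transonic shocks\\ with trapped sound rays in divergent nozzles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}
\begin{minipage}{130mm}{\small
\textbf{Abstract}: We study the dynamical stability of a transonic shock for the three-dimensional Euler equations in a divergent nozzle with plane walls and prescribed exit pressure. When the exit Mach number is below an explicit value, about $0.592$ for air, the subsonic flow traps sound rays, which reach neither the shock nor the exit. We prove that this does not destroy stability. For any shock strength and any nozzle length, spectral stability implies global nonlinear stability, and a growing mode implies nonlinear instability. For $1\le\gamma\le5/3$, every shock is spectrally stable if the nozzle is narrow enough. A perturbation that is small in $C^N$ decays like $t^{-2N+O(1)}$. Below the critical Mach number this rate is sharp, so the exponential decay of the quasi-one-dimensional theory fails.\\
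\textbf{Keywords}: Compressible Euler equations, Transonic shock wave, Global existence, Dynamical stability, Trapped rays\\
\textbf{Mathematics Subject Classification 2020}: 35B35, 35L67, 35Q31, 76H05.}
\end{minipage}
\end{center}

\section{Introduction}

A shock standing in a divergent nozzle is constantly struck by sound waves from the subsonic gas behind it. It answers by moving, and by sending sound, vorticity and entropy downstream. This motion has been measured, for instance by Bruce and Babinsky \cite{BB}. In this paper we ask whether the shock returns to rest after a three-dimensional disturbance.

The steady flow pattern goes back to Courant and Friedrichs \cite{CF}. In the quasi-one-dimensional model, Liu \cite{Liu} found that a standing shock is stable where the duct widens and unstable where it narrows. Xin and Yin \cite{XY} proved global stability in two- and three-dimensional nozzles under symmetric perturbations, and Duan and Zhou \cite{DZ} treated symmetric perturbations of non-isentropic flow. Rauch, Xie and Xin \cite{RXX} obtained exponential decay for isentropic quasi-one-dimensional flow with any slope and any shock strength. Ohnawa and Suzuki \cite{OS} included the sonic throat. Zhang, Qu and Yu \cite{ZQY} constructed exponentially stable time-periodic shocks for isothermal flow, and Qu, Wang, Yu and Zhang \cite{QWYZ} did so for the full system. In all these works the flow depends on one space variable.

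Without symmetry, the known results are steady or local in time. Structural stability under steady perturbations was proved by Li, Xin and Yin \cite{LXY} in the plane, and by Weng and Xin \cite{WX} in the three-dimensional nozzle used below. Majda \cite{Ma} and M\'etivier \cite{Me} constructed multidimensional shock fronts for short times; see \cite{FHXX} for potential flow in a nozzle.

We consider the Euler equations of a polytropic gas,
\begin{equation}\label{euler}
\left\{\begin{aligned}
&\rho_t+\operatorname{div}(\rho\mathbf v)=0,\qquad
(\rho\mathbf v)_t+\operatorname{div}(\rho\mathbf v\otimes\mathbf v)+\nabla p=0,\\
&\Big(\frac{\rho|\mathbf v|^2}2+\frac p{\gamma-1}\Big)_t
+\operatorname{div}\Big[\Big(\frac{\rho|\mathbf v|^2}2+\frac{\gamma p}{\gamma-1}\Big)\mathbf v\Big]=0 .
\end{aligned}\right.
\end{equation}
We allow $\gamma=1$, in which case the last equation is replaced by $p=\rho$, as in \cite{ZQY}. Put $S=\ln(p\rho^{-\gamma})$ and $\mathcal U=(p,\mathbf v,S)$. In cylindrical coordinates $(r,y_1,y_2)$, where $y_1$ is the angle, the nozzle is
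$$r_0<r<r_1,\qquad 0<y_1<l_1,\qquad 0<y_2<l_2 .$$
The background solution is any steady radial outflow with a shock at $r=r_s\in(r_0,r_1)$. It equals a supersonic flow $\bar{\mathcal U}^-(r)$ for $r<r_s$ and a subsonic flow $\bar{\mathcal U}^+(r)$ for $r>r_s$. Both are continued slightly across $r_s$. The boundary conditions are
\begin{equation}\label{bc}
\mathcal U=\bar{\mathcal U}^-\ \text{ at } r=r_0,\qquad p=\bar p^+\ \text{ at } r=r_1,\qquad \mathbf v\cdot\mathbf n=0\ \text{ on the walls}.
\end{equation}

\begin{definition}
A \emph{transonic shock solution} consists of a smooth front $r=r_s+\xi(t,y)$, a smooth supersonic solution $\mathcal U^-$ before it and a smooth subsonic solution $\mathcal U^+$ behind it, satisfying \eqref{bc} and the Rankine--Hugoniot conditions. Its distance from the background is
$$\cE_m(t)=\|\xi(t)\|_{C^m}+\sum_\pm\|\mathcal U^\pm(t)-\bar{\mathcal U}^\pm\|_{C^m},$$
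each norm being taken on the corresponding side of the front. Initial data are \emph{admissible} if they satisfy the compatibility conditions of all orders at the inlet, the front and the exit, and remain piecewise smooth after reflection in the walls (odd for the normal velocity, even for the other unknowns).
\end{definition}

By reflection we work with $y\in\mathbb T^2=(\mathbb R/2l_1\mathbb Z)\times(\mathbb R/2l_2\mathbb Z)$. The dual lattice is $\Gamma=\frac\pi{l_1}\mathbb Z\times\frac\pi{l_2}\mathbb Z$. Uniqueness preserves the reflection symmetry, and hence the wall condition.

To state the results, choose units in which the critical speed of the background is $1$. Let $u,c$ and $M=u/c$ be the speed, sound speed and Mach number of $\bar{\mathcal U}^+$, and set
\begin{equation}\label{not}
\mu=\frac{\gamma-1}{\gamma+1},\quad x=u^2,\quad w=1-x,\quad \vartheta=1-\mu x,\quad
\kappa=\frac{u(r_s)}{r_s},\quad z=\int_{r_s}^r\frac{dr}{u(1-M^2)}\in[0,z_1].
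\end{equation}
A prime means $d/dz$. For $\lambda\in\mathbb C$ and $\eta\in\mathbb R^2$ let
$$V=w\Big(\frac{\eta_1^2}{r^2}+\eta_2^2\Big),\qquad q=\frac{(1-\mu)\lambda^2+V}{\vartheta},\qquad
\sigma_0=\frac{\kappa-w(0)\lambda}{\vartheta(0)} .$$
Define the Evans function $\cD(\lambda,\eta)=\Psi'(z_1)$, where
\begin{equation}\label{evans}
\Psi'=\lambda\Psi+x\mathcal H+w\sigma_0,\quad \mathcal H'=\lambda\mathcal H+q\Psi,\qquad
\Psi(0)=1,\quad \mathcal H(0)=\lambda+(1+\mu)\sigma_0 .
\end{equation}
Its zeros correspond to the normal modes $e^{\lambda t+i\eta\cdot y}$. The shock is \emph{spectrally stable} if
\begin{equation}\label{S}
\cD(\lambda,\eta)\ne0\qquad\text{for all } \re\lambda\ge0,\ \eta\in\Gamma .
\end{equation}
Finally, let $M_*\in(0,1)$ be the root of
\begin{equation}\label{Mstar}
2(1-M_*^2)^2=(\gamma+1)M_*^2 .
\end{equation}

Our main results are the following.

\begin{theorem}[Nonlinear stability and instability]\label{t1}
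There is an integer $N_0$ such that the following holds for every $\gamma\ge1$ and every background solution.

1) Assume \eqref{S} and let $N\ge N_0$. There are $\varepsilon_0,C>0$ such that admissible data with $\cE_N(0)\le\varepsilon_0$ generate a unique global transonic shock solution, and
\begin{equation}\label{decay}
\cE_m(t)\le C\,\cE_N(0)\,(1+t)^{20-2(N-m)},\qquad t\ge0,\quad 0\le m\le N-10 .
\end{equation}

2) Assume that $\cD(\lambda,\eta)=0$ for some $\re\lambda>0$, $\eta\in\Gamma$. Then there is $\varepsilon_1>0$ such that, for every $N$, there are admissible data with $\cE_N(0)$ arbitrarily small and $\cE_{N_0}(t)\ge\varepsilon_1$ at some time $t$.
\end{theorem}

\begin{theorem}[Every shock is stable in a narrow nozzle]\label{t2}
For every $\gamma\ge1$ and every background solution, the zeros of $\cD$ in $\{\re\lambda\ge0\}\times\mathbb R^2$ form a bounded set. If $1\le\gamma\le5/3$, none of them has $\eta=0$. In that case there is $l_*>0$, depending only on the background, such that \eqref{S} and the conclusion of Theorem~\ref{t1}, 1) hold whenever $l_1,l_2\le l_*$.
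\end{theorem}

\begin{theorem}[Sharpness of the decay rate]\label{t3}
Assume \eqref{S} and $M(r_1)<M_*$. If an estimate $\cE_0(t)\le C\cE_N(0)(1+t)^{-k}$ holds for all admissible data with $\cE_N(0)$ small, then $k\le2N+2$. In particular, the shock is not exponentially stable with respect to any $C^N$ norm.
\end{theorem}

The main difficulty has no one-dimensional counterpart. Sound loses energy only at the shock and at the exit. However, every cylinder $r=\text{const}$ on which $M<M_*$ carries sound rays that stay on it forever. For air, $M(r_1)<M_*$ holds as soon as $r_1\ge1.2\,r_s$, and also whenever the Mach number ahead of the shock is at least $2$. So trapping is the usual situation. It causes a loss of derivatives in the linear decay estimate, while the free boundary problem is quasilinear.

We combine two estimates. The first is a resolvent bound for the background, with a loss of half a derivative. The second comes from a flux that is dissipative at both boundaries for every shock strength. It ignores the trapped rays, and so it survives perturbation of the coefficients. Applied on the time intervals $[\tau,\tau^2]$, it shows that the highest norm grows at most like $t^{10}$, however many derivatives this norm contains. Interpolation with the decaying low norm then closes the argument.

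Several ideas are borrowed. Pairing a degenerate estimate on the stationary background with a robust top order estimate is the strategy of \cite{DHRT} for waves on black holes. Our linear variables are adapted from the theory of accretion shocks \cite{Fo}. The flux is a symmetrizer in the sense of Kreiss \cite{Kr}, and its acoustic part is a multidimensional form of the energy flux in \cite{RXX}. The multiplier in the Appendix is of the Morawetz type used at photon spheres, see \cite{MMTT}. The instability proof follows the scheme of \cite{GS}.

\begin{remark}
There is no restriction on the shock strength, the nozzle length or the area ratio. Plane flow in a sector is included, as the case of solutions independent of $y_2$.
\end{remark}

\begin{remark}
In a wide nozzle, Theorem~\ref{t2} reduces \eqref{S} to finitely many $\eta$ and a compact set of $\lambda$. We do not claim that \eqref{S} always holds there, and we do not treat zeros on the imaginary axis. Under \eqref{S}, estimate \eqref{res} below gives a unique smooth periodic response of the linearized flow to any smooth time-periodic exit pressure. The nonlinear periodic problem is not treated here.
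\end{remark}

Section 2 reformulates the problem. Section 3 contains the linear estimates and proves Theorem~\ref{t2}. Section 4 proves stability. Section 5 proves instability and Theorem~\ref{t3}. Two results on ordinary differential equations are proved in the Appendix.

\section{Preliminaries}

Large and small positive constants are denoted by $C$ and $c_0$. The norm $\|\cdot\|$ is the $L^2$ norm in all the variables present. For a time interval $I$, the spaces $H^m(I)$ and $C^m(I)$ refer to $I\times[0,z_1]\times\mathbb T^2$, or to $I\times\mathbb T^2$ for boundary data. We write $I_t=[t-1,t]$ and $\partial=(\partial_0,\partial_1,\partial_2)=(\partial_t,\partial_{y_1},\partial_{y_2})$.

\subsection{The steady solution and its trapped rays}

On both steady branches $r\bar\rho u$ has the same constant value, and $c^2=(1-\mu u^2)/(1-\mu)$. Prandtl's relation at the shock is $u_-u_+=1$. Since $c_-^2>0$, it follows that $\mu<x(0)<1$. On the subsonic branch
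$$\vartheta=w+(1-\mu)x,\qquad 1-M^2=\frac w\vartheta,\qquad \frac ru\frac{du}{dr}=-\frac\vartheta w .$$
Thus $x'<0$, $M'<0$ and $\bar\rho'>0$. Differentiating $V$ gives
\begin{equation}\label{Vp}
V'=\frac{2xu}r\,(\eta_2^2-\eta_1^2g),\qquad g=\frac{w(1-M^2)-x}{r^2x}.
\end{equation}
Here $g>0$ exactly when $M<M_*$. The numerator of $g$ has positive derivative, and $(r^2x)^{-1}$ is proportional to $\bar\rho^2$. Hence $g'>0$ wherever $g\ge0$. The trapped rays lie over the zeros of $V'$.

\begin{lemma}\label{lV}
Let $\eta\ne0$ and let $z_*$ be the maximum point of $V$ on $[0,z_1]$. Then
$$-(z-z_*)V'\ge c_0|\eta|^2(z-z_*)^2 .$$
\end{lemma}

\begin{proof}
Let $|\eta|=1$ and $f=\eta_2^2-\eta_1^2g$. At a zero of $f$ we have $\eta_1\ne0$ and $g\ge0$, so $f'<0$. By compactness, $f'\le-c_0$ whenever $|f|\le c_0$. If $z_*>0$ then $f(z_*)\ge0$, and therefore $f(z)\ge c_0\min(1,z_*-z)$ for $z<z_*$. The case $z>z_*$ is symmetric.
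\end{proof}

\subsection{The equivalent system}

In the supersonic region all radial characteristic speeds exceed a positive constant. So $\mathcal U^-=\bar{\mathcal U}^-$ after a fixed time, as long as the perturbation stays small. In this subsection we assume that this is the case.

Behind the shock write $\mathbf v=(u+v,v_1,v_2)$, $P=(p-\bar p)/\bar\rho$ and $s=(S-\bar S)/\gamma$. The unknown is $U=(W_0,W_1,W_2,B,s)$, where
$$W_0=-uv-P+\frac{xs}2,\qquad W_1=rv_1,\qquad W_2=v_2,\qquad B=\frac vu+\frac P{c^2}-\frac s2 .$$
This change of variables is invertible, and
$$\Pi:=W_0+xB=-(1-M^2)P .$$
For $\gamma=1$ we keep $s$ as a transported unknown, which vanishes in the nonlinear problem.

Put $D=\partial_t+u\partial_r$. The linearized equations are
\begin{gather*}
Ds=0,\qquad v_t+(uv+P)_r=uu_rs,\qquad DW_j+\partial_jP=0\quad(j=1,2),\\
D(P/c^2)+u(v/u)_r+r^{-2}\partial_1W_1+\partial_2W_2=0 .
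\end{gather*}
The first two give $DW_0+P_t=0$. With $\mathsf D=(1-M^2)D=\partial_z+(1-M^2)\partial_t$, the system becomes
\begin{equation}\label{lin}
\begin{gathered}
\mathsf DW=\partial\Pi,\qquad \mathsf DB=\mathsf N,\qquad \mathsf Ds=0,\\
\mathsf N:=B_t+\frac1\vartheta\Big[(1-\mu)\partial_tW_0+\frac w2s_t-w\big(r^{-2}\partial_1W_1+\partial_2W_2\big)\Big].
\end{gathered}
\end{equation}

Let $\psi=(u_--u_+)\xi$. The Rankine--Hugoniot conditions express $U$ on the front as a smooth function of $(\psi,\partial\psi)$. We compute its linear part. Continuity of the tangential velocity gives $W_j=\partial_j\psi$ for $j=1,2$. On both branches $(\bar p+\bar\rho u^2)_r=-\bar\rho u^2/r$. So conservation of mass, normal momentum and energy give
$$\frac vu+\frac P{c^2}-s=\psi_t,\qquad P+uv+x\psi_t=-\kappa\psi,\qquad s=2\mu(W_0-\psi_t).$$
These relations say that $U=\mathsf R\psi$, where
\begin{equation}\label{R}
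\mathsf R\psi=(\psi_t+\sigma,\ \partial_1\psi,\ \partial_2\psi,\ \psi_t+\mu\sigma,\ 2\mu\sigma),\qquad
\sigma=\frac{\kappa\psi-w(0)\psi_t}{\vartheta(0)} .
\end{equation}
The solution of \eqref{lin} with $U|_{z=0}=\mathsf R\psi$ and $\psi=e^{\lambda t+i\eta\cdot y}$ is
$$U=\psi\,e^{-\lambda\int_0^z(1-M^2)}\,(\lambda\Psi+\sigma_0,\ i\eta\Psi,\ \mathcal H-\sigma_0,\ 2\mu\sigma_0),$$
with $(\Psi,\mathcal H)$ from \eqref{evans}. For this solution, $\Pi(z_1)=0$ if and only if $\cD(\lambda,\eta)=0$.

We fix the front by the substitution $r=r(z)+\chi(z)\xi(t,y)$, where $\chi=1$ near $0$ and $\chi=0$ near $z_1$. To any pair $(U,\psi)$ we associate
$$Z=(U,\psi,\partial\psi).$$
The surfaces $z=\text{const}$ are noncharacteristic. So the nonlinear problem takes the form
\begin{equation}\label{nl}
\cP_Z(U,\psi)=\big(\mathcal Q_1(z,Z),\ \mathcal Q_2(\psi,\partial\psi),\ 0\big),
\end{equation}
where $\mathcal Q_1,\mathcal Q_2$ are smooth and vanish to second order at $Z=0$. Here, for a function $b(t,z,y)$ with small values,
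$$\cP_b(U,\psi)=\Big(U'-\sum_{j=0}^2A^j(z,b)\partial_jU,\quad U|_{z=0}-\mathsf R\psi,\quad \Pi|_{z=z_1}\Big).$$
For constant $b$ and $z$, the first component is the principal part of the Euler equations at a constant state, written in affine coordinates. For $b=0$ it is \eqref{lin}. We write $\cP_b(U,\psi)=(F,G)$, where $G$ collects the two boundary terms.

\subsection{Local theory}

Shocks in polytropic and isothermal gases satisfy Majda's uniform stability condition. The exit condition is strictly dissipative. Indeed, one characteristic enters there, and the energy flux $u(P^2/c^2+v^2+v_1^2+v_2^2+s^2)+2Pv$ is positive definite on $P=0$. Finite speed of propagation allows the boundaries to be treated separately. We therefore have the following standard facts, see \cite{Kr,Ma,Me} and \cite[Chapters 9, 11, 12, 15]{BS}.

\begin{proposition}\label{loc}
1) Admissible data with $\cE_2(0)$ small generate a unique transonic shock solution, which continues as long as $\cE_2$ stays small. Given $T$ and $N\ge6$, if $\varepsilon=\cE_N(0)$ is small enough, the solution exists on $[0,T]$. On this interval $\mathcal U^\pm-\bar{\mathcal U}^\pm=O(\varepsilon)$ in $H^{N-2}$ and $\xi=O(\varepsilon)$ in $H^{N-1}$.

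2) Let $b$ be smooth, compactly supported and small in $C^1$. For smooth $(F,G)$ vanishing in the past, the problem $\cP_b(U,\psi)=(F,G)$ has a smooth solution vanishing in the past, called the forward solution. It is unique on each interval $t\le T$. For $b=0$ there are $\delta_1,C>0$, independent of $T,l_1,l_2$, with
\begin{equation}\label{KM}
\|e^{-\delta_1t}Z\|_{L^2(t\le T)}\le C\|e^{-\delta_1t}(F,G)\|_{L^2(t\le T)} .
\end{equation}
\end{proposition}

Apply \eqref{KM} to a normal mode cut off in the distant past. This shows that
\begin{equation}\label{right}
\cD(\lambda,\eta)\ne0\qquad\text{for }\re\lambda>\delta_1,\ \eta\in\mathbb R^2 .
\end{equation}
We fix $\delta_0=2\delta_1+1$.

\subsection{Two results on the acoustic ODE system}

From now on $\lambda=\delta+i\omega$ with $0\le\delta\le\delta_0$. We set $\zeta=(\omega,\eta)\in\mathbb R^3$, $\Lambda=(1+|\zeta|^2)^{1/2}$ and
$$\mathsf K=\begin{pmatrix}0&\Lambda x\\ q/\Lambda&0\end{pmatrix}.$$
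The values of $q$ and $\mathsf K$ at $\delta=0$ are real, and are denoted by $q_0$ and $\mathsf K_0$. The following theorems are proved in the Appendix.

\medskip\noindent\textbf{Theorem A.1} \textit{(Estimate through the trapped rays). If $\Lambda$ is large and $\ba'=\mathsf K_0\ba+f$ on $[0,z_1]$, then}
$$\|\ba\|^2\le C\Lambda^{1/2}\big(|\ba(0)|^2+|\ba(z_1)|^2+\|f\|\,\|\ba\|\big).$$

\noindent\textbf{Theorem A.2} \textit{(Weakly damped waves). Let $M(r_1)<M_*$ and $0<a<1/2$. There is a sequence $(\omega,\eta)\in\mathbb R\times\Gamma$ with $\eta_1\eta_2\ne0$ and $\Lambda\to\infty$, and there are smooth functions $\phi$ vanishing near $z=0$, such that, with $H=\phi'/x$,
$$\Lambda\|\phi\|=1,\qquad \|H\|\le C,\qquad \phi(z_1)=0,\qquad |H(z_1)|^2\le C\Lambda^{-a},$$
and $H'-q_0\phi=O(\Lambda^{-\infty})$ in every $C^m$ norm.}

\section{Estimates for the linearized problem}

\subsection{A dissipative flux}

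After replacing $\partial$ by $(\lambda,i\eta)$, the equation $\cP_0(U,\psi)=(F,G)$ becomes a boundary value problem for an ordinary differential system
\begin{equation}\label{ode}
U'=\cA U+F,\qquad \cA U=(M^2-1)\lambda U+(\partial\Pi,\mathsf N,0).
\end{equation}
In this subsection $\Lambda$ is large. All matrices below are classical symbols in $\zeta$, uniformly in $z$ and $\delta$. Their principal parts are obtained by setting $\delta=\kappa=0$ and $\Lambda=|\zeta|$.

We first separate sound from vorticity and entropy. Put $\be=(\Lambda^{-1}\partial\times W,s)$ and $\ba^0=(\Lambda\phi,H)$, where
\begin{equation}\label{phiH}
\lambda\phi+xH=\Pi,\qquad q\phi+\lambda H=\mathsf N .
\end{equation}
The determinant of this system satisfies
\begin{equation}\label{det}
|\lambda^2-xq|=\vartheta^{-1}|w\lambda^2-xV|\ge c_0\Lambda^2 .
\end{equation}
If $\be=0$, then $W$ is a multiple of $\partial$, and \eqref{phiH} shows that $U=(\partial\phi,H,0)$. The same is true for the principal parts, so $|U|\simeq|\ba^0|+|\be|$. It also follows that the $z$-derivative of the map $U\mapsto\ba^0$ vanishes on $\{\be=0\}$. This derivative can thus be written as $U\mapsto\mathsf C\be$, with $\mathsf C$ of order zero.

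The vector $(\partial\Pi,\mathsf N,0)$ in \eqref{ode} has $\be=0$, and its $(\phi,H)$ components are $(\Pi,\mathsf N)$. Hence $(\ba^0)'=(M^2\lambda+\mathsf K)\ba^0+\mathsf C\be+O(|F|)$. By \eqref{det}, $(\lambda+\mathsf K)^{-1}$ has order $-1$. We set $\ba=\ba^0+(\lambda+\mathsf K)^{-1}\mathsf C\be$ and obtain
\begin{equation}\label{split}
\ba'=(M^2\lambda+\mathsf K)\ba+O(|F|+\Lambda^{-1}|U|),\qquad \be'=(M^2-1)\lambda\be+O(|F|).
\end{equation}
From now on $(\Lambda\phi,H)$ are the components of $\ba$. Then \eqref{phiH} still holds for the principal parts.

\begin{lemma}\label{flux}
There are $\Lambda_0$, smooth cutoffs $\chi_0,\chi_1$ of degree zero in $\zeta$, and a Hermitian form $Q(z,\lambda,\eta)[U]$ of order zero with the following properties for $\Lambda\ge\Lambda_0$:
\begin{align}
(Q'+Q\cA+\cA^*Q)[U]&\ge c_0\delta|U|^2+\Lambda(\chi_0^2+\chi_1^2)|\ba|^2-C\Lambda^{-1}|U|^2,\label{Qa}\\
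Q[U]&\ge c_0(|U|^2+\Lambda^2|\psi|^2)-C|U-\mathsf R\psi|^2\quad\text{at }z=0,\label{Qb}\\
Q[U]&\le-c_0|U|^2+C|\Pi|^2\quad\text{at }z=z_1.\label{Qc}
\end{align}
\end{lemma}

\begin{proof}
Let $J=\re(\overline{\lambda\phi}H)$ and $J_1=\Lambda\re(\bar\phi H)$. Along solutions of $\ba'=(M^2\lambda+\mathsf K)\ba$,
\begin{align*}
J'&=\delta\Big(x|H|^2+\frac{|\lambda\phi|^2}{c^2}+\frac V\vartheta|\phi|^2+2M^2J\Big)\ge c_0\delta|\ba|^2,\\
J_1'&=\Lambda\big(x|H|^2+\re q\,|\phi|^2\big)+2M^2\delta J_1 .
\end{align*}
The inequality uses $2M|J|\le x|H|^2+|\lambda\phi|^2/c^2$ and $M<1$.

Next we evaluate the principal parts of these forms on the boundary subspaces. At the shock let $U=\mathsf R\psi$ with $\psi=1$, $\lambda=i\omega$ and $\sigma=-w\lambda/\vartheta$. Then
$$U=(\partial\psi,\ \lambda+\mu\sigma,\ 0)+\sigma(1,0,0,0,2\mu).$$
The last term has $\Pi=\sigma$ and $\mathsf N=\lambda\sigma$. So \eqref{phiH} gives
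$$\phi=1+\frac{w\lambda\sigma}{\lambda^2-xq_0},\qquad H=\lambda+\mu\sigma+\frac{(\lambda^2-q_0)\sigma}{\lambda^2-xq_0}.$$
Thus $\phi$ is real, $H$ is imaginary and $J_1=0$. Moreover $\ba\ne0$, because $\Pi=2M^2\lambda$, and $\phi=1$ when $\omega=0$.

Suppose that $q_0\le0$ at the shock. Then $\omega\ne0$, and $n=q_0/\lambda^2$ lies in $[0,(1-\mu)/\vartheta]$. Hence $1-xn\ge w/\vartheta$, and
$$\phi=1-\frac{w^2}{\vartheta(1-xn)}\ge x>0,\qquad
\frac H\lambda=1-\frac w\vartheta\Big(\mu+\frac{1-n}{1-xn}\Big)\ge\frac{x-\mu}\vartheta>0 .$$
So $J>0$ for these directions, whatever the shock strength. The closed set $\Sigma$ of directions $\zeta$ for which $J\le0$ is therefore contained in $\{q_0(0,\zeta)>0\}$.

At the exit, $\Pi=0$ means $H=-i\omega\phi/x$. Hence $J_1=0$ and $J=-\omega^2|\phi|^2/x$. If $\omega=0$, then $q_0>0$.

Choose $\chi_0,\chi_1$ supported in $\{q_0>0\}$ such that
$$\chi_0=1\text{ on }\{0\}\times\Sigma,\quad \chi_0=0\text{ at }z_1,\qquad
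\chi_1=1\text{ on }\{z_1\}\times\{\omega=0\},\quad \chi_1=0\text{ at }0 .$$
Define
\begin{equation}\label{Q}
Q=J-c_1|\be|^2+\chi_0^2\big(C_1J_1+|\ba|^2\big)+\chi_1^2\big(C_1J_1-|\ba|^2\big).
\end{equation}
For the principal parts, $|J|\le|\ba|^2/2$. So for small $c_1>0$ the principal part of $Q$ is positive on the shock subspace and negative on the exit subspace, in every direction $\zeta$. Compactness of the sphere gives \eqref{Qb} and \eqref{Qc} for large $\Lambda$.

On the supports of the $\chi_j$ we have $J_1'\ge c_0\Lambda|\ba|^2$, while $(|\ba|^2)'=O(\Lambda|\ba|^2)$. Take $C_1$ large. The terms containing $\chi_j\chi_j'$ are bounded by $\Lambda\chi_j^2|\ba|^2+C\Lambda^{-1}|\ba|^2$. Finally $-(|\be|^2)'=2\delta(1-M^2)|\be|^2$. Together with \eqref{split} for $F=0$, this proves \eqref{Qa}.
\end{proof}

\subsection{The resolvent and linear decay}

\begin{lemma}\label{lres}
For large $\Lambda$ and all $\eta\in\mathbb R^2$, solutions of \eqref{ode} with boundary data $G$ satisfy
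\begin{equation}\label{res}
(\delta+\Lambda^{-1/2})\|Z\|^2\le C\big(\|F\|\,\|Z\|+|G|^2\big).
\end{equation}
Under \eqref{S}, the problem is uniquely solvable and \eqref{res} holds for all $\omega\in\mathbb R$ and $\eta\in\Gamma$.
\end{lemma}

\begin{proof}
Let $X=\|F\|\|U\|+|G|^2+\Lambda^{-1}\|U\|^2$. Integrating $Q[U]'$ over $[0,z_1]$ gives
$$\delta\|U\|^2+|U(0)|^2+|U(z_1)|^2+\Lambda^2|\psi|^2\le CX .$$
By \eqref{split}, $(|\be|^2)'\le C|F||U|$, so $\|\be\|^2\le CX$. Theorem A.1 applies to $\ba\exp(-i\omega\int_0^zM^2)$ with $|f|\le C|F|+C(\delta+\Lambda^{-1})|U|$. It gives $\Lambda^{-1/2}\|\ba\|^2\le CX$. We add these estimates and absorb $\Lambda^{-1}\|U\|^2$ to get \eqref{res}.

The problem imposes six linear conditions on the six numbers $(U(0),\psi)$. It is thus uniquely solvable exactly when $\cD\ne0$. Under \eqref{S}, the remaining frequencies form a compact set on which the solution operator is continuous.
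\end{proof}

We write $\|f\|_\delta=\|e^{-\delta t}f\|$. Inside this norm, Fourier multipliers act on $e^{-\delta t}f$.

\begin{lemma}\label{ldec}
Assume \eqref{S}. Let $(F,G)$ be smooth and compactly supported in time, and let $Z$ correspond to the forward solution of $\cP_0(U,\psi)=(F,G)$. Then $e^{-\delta t}Z\in H^\infty(\mathbb R)$ for $0\le\delta\le\delta_0$, and
\begin{equation}\label{wt}
\|Z\|_\delta\le C\big(\delta^{-1}\|F\|_\delta+\delta^{-1/2}\|G\|_\delta\big),\qquad 0<\delta\le\delta_0 .
\end{equation}
If $(F,G)$ is supported in $|t-j|\le1$, then for every integer $n\ge0$,
\begin{equation}\label{lindec}
\|Z\|_{L^2(I_t)}\le C_n(1+|t-j|)^{-n}\|(F,G)\|_{H^{(n+1)/2}} .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{KM}, $Z$ is given by Laplace inversion on $\re\lambda=\delta_0$. The solution operator $\mathcal R(\lambda,\eta)$ of \eqref{ode} is holomorphic in $\lambda$ on the closed strip, with norm at most $C\Lambda^{1/2}$. The transforms of $F$ and $G$ decrease rapidly. So we may move the contour to any line $\re\lambda=\delta\ge0$. This gives tangential regularity, and the equation gives regularity in $z$. Plancherel's theorem and \eqref{res} give \eqref{wt}.

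The transformed operator $\cP_0$ is affine in $\lambda$, and its $\lambda$-derivative $\dot{\cP}$ is bounded by $C(\|U\|+|\psi|)$. Hence $\partial_\lambda^n\mathcal R=n!(-\mathcal R\dot{\cP})^n\mathcal R=O(\Lambda^{(n+1)/2})$. For $j=0$, Plancherel's theorem on $\re\lambda=0$ now gives $\|(1+|t|)^nZ\|\le C_n\|(F,G)\|_{H^{(n+1)/2}}$. Translation in time gives \eqref{lindec}.
\end{proof}

\subsection{Perturbation of the coefficients}

The next estimate loses no derivatives. Its constant grows only polynomially in the time scale $1/\delta$.

\begin{lemma}\label{rob}
Assume \eqref{S}. There are a universal integer $k_0\ge3$ and constants $c_0,C$ with the following property. Let $0<\delta\le\delta_0$, let $I$ be a compact interval of length at least $1$, and let $b$ be smooth with $\|b\|_{C^{k_0}(I)}\le c_0\delta^2$. If $(U,\psi)$ is smooth on $I$ and vanishes near the left endpoint of $I$, then
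\begin{equation}\label{robust}
\|e^{-\delta t}Z\|_{L^2(I)}\le C\delta^{-2}\|e^{-\delta t}\cP_b(U,\psi)\|_{L^2(I)} .
\end{equation}
If instead of \eqref{S} we only know that $\cD\ne0$ on $\{\re\lambda\ge\delta\}\times\Gamma$ for one $\delta\in(0,\delta_0]$, the conclusion holds for that $\delta$, with constants depending on it.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to the whole line.} Extend $b$ to a smooth, compactly supported function with $\epsilon:=\|b\|_{C^{k_0}(\mathbb R)}\le C\|b\|_{C^{k_0}(I)}$. Extend $(F,G)=\cP_b(U,\psi)$ by zero to the past. Extend it smoothly to the future, with compact support and with arbitrarily small additional $L^2$ norm. The forward solution extends $(U,\psi)$. It is also a forward solution for $\cP_0$, with smooth compactly supported data. By Lemma~\ref{ldec}, $e^{-\delta t}Z\in H^\infty$. It remains to prove that $\|Z\|_\delta\le C\delta^{-2}\|(F,G)\|_\delta$.

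\emph{Step 2: a normal form.} Let $\cA^b=i\sum_jA^j(z,b)\zeta_j$, so that $\cA^0$ is the principal part of $\cA$. The matrix $\cA^b$ comes from the Euler equations at a constant state. It therefore has a semisimple imaginary triple eigenvalue, and its other two eigenvalues are $i$ times the roots of a real quadratic polynomial. By \eqref{det}, the two groups are separated for small $b$ and all $\zeta\ne0$.

Let $\pi^b$ be the spectral projection on the second group. It is smooth, and $\pi^0$ projects on $\{\be=0\}$ along $\{\ba=0\}$. Conjugation by $\pi^0\pi^b+(1-\pi^0)(1-\pi^b)$ makes $\cA^b$ block diagonal for this splitting. The $2\times2$ block is an imaginary scalar plus a traceless matrix $\mathsf K^b$, which is close to $\mathsf K_0$ and has real determinant. Conjugate it by the matrix with rows $(1,0)$ and $(1,0)\mathsf K^b/(|\zeta|x)$. The result has the form of $\mathsf K_0$, with $q_0$ replaced by another real number.

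We have found a smooth matrix $\mathsf T(z,b,\zeta)$ of degree zero, equal to $1$ at $b=0$, such that $\mathcal B=\mathsf T\cA^b\mathsf T^{-1}-\cA^0$ acts by
\begin{equation}\label{B}
\be\mapsto im_0\be,\qquad \ba\mapsto\begin{pmatrix}im_1&0\\ m_2&im_1\end{pmatrix}\ba .
\end{equation}
The $m_j$ are real, have degree one and vanish at $b=0$. The principal parts of $J$ and $|\be|^2$ are conserved by the flow of \eqref{B}. By \eqref{Q}, the principal part of $Q\mathcal B+\mathcal B^*Q$ is thus $\sum_j\chi_j^2\,\ba^*R_j\ba$, where the $R_j$ have degree one and vanish at $b=0$.

\emph{Step 3: high frequencies.} We use the standard pseudodifferential calculus in $(t,y)$. Its remainders are bounded by finitely many derivatives of the symbols, and this fixes $k_0$. Let $\beta$ be a Fourier multiplier supported in $\Lambda\ge\Lambda_0$ and equal to $1$ for $\Lambda\ge2\Lambda_0$. Put
$$\tilde U=\big(1+\beta\Op(\mathsf T-1)\big)\beta(e^{-\delta t}U),\qquad \tilde\psi=\beta(e^{-\delta t}\psi).$$
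Then
$$\tilde U'=\Op(\cA)\tilde U+\beta\Op(\mathcal B)\tilde U+\tilde F,\qquad \|\tilde F\|\le C\|F\|_\delta+C\epsilon\|U\|_\delta .$$
Indeed, the terms independent of $b$ are Fourier multipliers and cancel exactly. The other terms have size $\epsilon$, and their principal symbols cancel by the definition of $\mathcal B$. By Step 2 and the same calculus,
$$\big|\re\langle\Op(Q)\beta\Op(\mathcal B)\tilde U,\tilde U\rangle\big|
\le C\epsilon\sum_j\|\Lambda^{1/2}\chi_j\ba(\tilde U)\|^2+C\epsilon\|\tilde U\|^2 .$$
The first term on the right is absorbed by \eqref{Qa}. On each boundary, $\tilde U-\beta(e^{-\delta t}U)$ has $L^2$ norm at most $C\epsilon$ times that of $\tilde U$. This error is absorbed by \eqref{Qb} and \eqref{Qc}, applied to $(\tilde U,\tilde\psi)$. We integrate the $z$-derivative of $\langle\Op(Q)\tilde U,\tilde U\rangle$ and use $\|(1-\beta)Z\|_\delta\le C\|\Lambda^{-1/2}Z\|_\delta$. The result is
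\begin{equation}\label{hf}
\delta\|Z\|_\delta^2\le C\big(\|F\|_\delta\|Z\|_\delta+\|G\|_\delta^2+\epsilon\|Z\|_\delta^2+\|\Lambda^{-1/2}Z\|_\delta^2\big).
\end{equation}

\emph{Step 4: the lower order term.} The operator $\Lambda^{-1}(\cP_b-\cP_0)$ has norm $O(\epsilon)$. So the background estimate \eqref{res} gives
$$\|\Lambda^{-1}Z\|_\delta\le C\delta^{-1}\big(\|(F,G)\|_\delta+\epsilon\|Z\|_\delta\big).$$
Insert this in \eqref{hf}, using $\|\Lambda^{-1/2}Z\|_\delta^2\le\|Z\|_\delta\|\Lambda^{-1}Z\|_\delta$. If $\epsilon/\delta^2$ is small, the terms containing $\epsilon$ are absorbed and \eqref{robust} follows.

We used the resolvent only on $\delta\le\re\lambda\le\delta_0$. This proves the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

The zero set is bounded by \eqref{right} and the first part of Lemma~\ref{lres}. For small $l_1,l_2$, every nonzero point of $\Gamma$ is large. It therefore remains to show that $\cD(\lambda,0)\ne0$ when $\re\lambda\ge0$ and $0\le\mu\le1/4$.

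Let $(\varphi,h)$ solve
$$\varphi'=-\lambda xh,\qquad h'=-\lambda(1-\mu)\varphi/\vartheta,\qquad \varphi(z_1)=x(z_1),\quad h(z_1)=1 .$$
From \eqref{evans} with $\eta=0$ we obtain
$$\Big(e^{-\lambda z}\big[\varphi\mathcal H+\lambda h\Psi+\sigma_0(\vartheta h-(1-\mu)\varphi)\big]\Big)'=\sigma_0e^{-\lambda z}\vartheta'h .$$
At $z_1$ the square bracket equals $\cD$. Put $R=\int_0^{z_1}e^{-\lambda z}\vartheta'h\,dz$. Integration gives, with all other functions evaluated at $z=0$,
\begin{equation}\label{XY}
\begin{gathered}
\vartheta e^{-\lambda z_1}\cD(\lambda,0)=\lambda X+\kappa Y,\\
Y=2\mu\varphi+\vartheta h+R,\qquad X=(\vartheta-2\mu w)\varphi+\vartheta xh-wR .
\end{gathered}
\end{equation}
Since $\kappa>0$, it suffices to prove that $\re(X\bar Y)>0$.

We have $\re(\bar\varphi h)'\le0$, so $\re(\bar\varphi h)\ge x(z_1)>0$. The function $\Theta=x\vartheta|h|^2+(1-\mu)|\varphi|^2$ satisfies
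$$\Theta'=(x\vartheta)'|h|^2-4(1-\mu)x\re\lambda\,\re(\bar\varphi h)\le-(1-2\mu x)|x'||h|^2 .$$
From here on all functions are evaluated at $z=0$. Let $\alpha_1=|\varphi|$, $\alpha_2=\sqrt x\,|h|>0$ and $\alpha^2=\alpha_1^2+\alpha_2^2$, so that $\Theta\le\vartheta\alpha^2$. Since $\vartheta'=\mu|x'|$, the Cauchy--Schwarz inequality yields
$$|R|^2\le\mu^2x\,\frac{\vartheta}{1-2\mu x}\,\alpha^2 .$$
For $\mu x\le1/4$ we have $\vartheta^3\le1-2\mu x$ and $\vartheta\le\frac32(1-2\mu x)$. Hence $\vartheta|R|\le\mu\sqrt x\,\alpha$ and $w|R|^2\le\frac3{32}\mu\alpha^2$.

In $\re(X\bar Y)$ the coefficient of $\re(\bar\varphi h)$ is positive. The terms linear in $R$ are $\re\big(\bar R[(\vartheta-4\mu w)\varphi+\vartheta(x-w)h]\big)$, and $0\le\vartheta-4\mu w\le\vartheta$. Also $2(\vartheta-2\mu w)\ge1+x/2$. Therefore
$$\re(X\bar Y)\ge\mu\Big(1+\frac x2\Big)\alpha_1^2+\vartheta^2\alpha_2^2-\mu\alpha(\sqrt x\,\alpha_1+\alpha_2)-\frac{3\mu}{32}\alpha^2 .$$
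Now use $\alpha\alpha_1\le\alpha_1^2+\frac12\alpha_2^2$ and $\alpha\alpha_2\le\frac14\alpha_1^2+\frac54\alpha_2^2$. We get
$$\re(X\bar Y)\ge\mu\Big(\frac{21}{32}+\frac x2-\sqrt x\Big)\alpha_1^2+\Big(\frac9{16}-\frac{59}{128}\Big)\alpha_2^2>0 .$$
This proves Theorem~\ref{t2}. \qed

\section{Stability of the transonic shock solution}

We prove Theorem~\ref{t1}, 1). Put
$$N_0=2k_0+13,\qquad \nu=N-2,\qquad k=2\nu-2k_0-16,\qquad \varepsilon=\cE_N(0).$$
Then $k\ge12$ and $2k\ge2\nu-10$. After a fixed shift of time, the supersonic flow is steady for $t\ge0$ and \eqref{nl} holds. By Proposition~\ref{loc}, $\|Z\|_{H^\nu([0,T_*])}\le C(T_*)\varepsilon$ for each fixed $T_*$ and small $\varepsilon$. Assume that the solution exists on $[0,T]$ and that
\begin{equation}\label{boot}
\|Z\|_{C^{k_0}(I_t)}\le\varepsilon^{1/2}t^{-k},\qquad 1\le t\le T .
\end{equation}
All constants below are independent of $T$ and $\varepsilon$.

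\begin{lemma}\label{top}
For small $\varepsilon$ and $1\le t\le T$ we have $\|Z\|_{H^\nu([0,t])}\le C\varepsilon t^{10}$.
\end{lemma}

\begin{proof}
Let $2\le\tau\le\tau_+\le\min(\tau^2,T)$, $I=[\tau-1,\tau_+]$ and $\delta=\tau^{-2}$. On $I$ the weight $e^{-\delta t}$ is comparable to $1$. By \eqref{boot}, $\|Z\|_{C^{k_0}(I)}\le\varepsilon^{1/2}\delta^2$. Let $\chi(t)$ vanish near $\tau-1$ and equal $1$ for $t\ge\tau$. For $|\alpha|\le\nu$, equation \eqref{nl} and Moser's product and commutator inequalities give
$$\|\cP_Z\partial^\alpha(\chi U,\chi\psi)\|_{L^2(I)}\le C\|Z\|_{H^\nu(I_\tau)}+C\|Z\|_{C^1(I)}\|Z\|_{H^\nu(I)} .$$
Here we used that $\partial^\alpha$ commutes with $\cP_0$, and that $\mathcal Q_2$ involves only $(\psi,\partial\psi)$. The constants do not depend on the length of $I$. Lemma~\ref{rob} with $b=Z$ now bounds all tangential derivatives of order at most $\nu$.

For the normal derivatives, write \eqref{nl} as $\cP_0(U,\psi)=\mathcal N$. On any interval $I$ of length at least $1$,
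\begin{equation}\label{quad}
\|\mathcal N\|_{H^m(I)}\le C\|Z\|_{C^1(I)}\|Z\|_{H^{m+1}(I)},\qquad m\le\nu-1 .
\end{equation}
This equation expresses $U'$ through tangential derivatives and $\mathcal N$. Induction on the number of $z$-derivatives gives
$$\|Z\|_{H^\nu(I)}\le C\tau^4\big(\|Z\|_{H^\nu(I_\tau)}+\varepsilon^{1/2}\tau^{-4}\|Z\|_{H^\nu(I)}\big).$$
The last term is absorbed. So for $\tau\ge T_*$, with $T_*$ large and fixed,
$$\|Z\|_{H^\nu([0,\tau_+])}\le\tau^5\|Z\|_{H^\nu([0,\tau])} .$$
Apply this with $\tau_j=T_*^{2^j}$. For $\tau_j\le t\le\tau_{j+1}$, the total factor is $\prod_{i\le j}\tau_i^5\le\tau_j^{10}\le t^{10}$.
\end{proof}

\begin{lemma}\label{low}
For small $\varepsilon$ and $1\le t\le T$ we have $\|Z\|_{L^2(I_t)}\le C\varepsilon t^{10-2\nu}$.
\end{lemma}

\begin{proof}
By \eqref{boot}, \eqref{quad} and Lemma~\ref{top},
$$\|\mathcal N\|_{H^{\nu-1}(I_\tau)}\le C\varepsilon\tau^{-2},\qquad \|\mathcal N\|_{H^2(I_\tau)}\le C\varepsilon\tau^{-2k},\qquad 1\le\tau\le T .$$
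Let $\chi(t)$ vanish near $0$ and equal $1$ for $t\ge1$. Then $\cP_0(\chi U,\chi\psi)$ obeys the same bounds. Extend it smoothly to $[T,T+1]$, keeping the bounds and making it vanish near $T+1$. Split it by a partition of unity into pieces supported in $[j-1,j+1]$, $j=0,1,\dots$. On $[1,T]$, the pair $(U,\psi)$ is the sum of the corresponding forward solutions.

Apply \eqref{lindec} with $n=2\nu-10$ when $j\le t/2$, and with $n=2$ when $j>t/2$. For $t\ge2$ this gives
$$\|Z\|_{L^2(I_t)}\le C\varepsilon t^{10-2\nu}\sum_j(1+j)^{-2}+C\varepsilon t^{-2k}\sum_j(1+|t-j|)^{-2}\le C\varepsilon t^{10-2\nu}.$$
For $t\le2$ the claim follows from the local theory.
\end{proof}

Interpolation between the two lemmas gives $\|Z\|_{H^m(I_t)}\le C\varepsilon t^{10-2(\nu-m)}$ for $0\le m\le\nu$. In four variables $H^{m+3}\subset C^m$. Hence
$$\|Z\|_{C^m(I_t)}\le C\varepsilon t^{16-2(\nu-m)},\qquad 0\le m\le\nu-3 .$$
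For $m=k_0$ the right side is $C\varepsilon t^{-k}$, which improves \eqref{boot} when $\varepsilon$ is small. By continuity and Proposition~\ref{loc}, the solution is global. Since $\nu=N-2$, the last estimate yields \eqref{decay}. \qed

\section{Instability and sharpness of the decay rate}

We first show that linear solutions are tangent to nonlinear ones.

\begin{lemma}\label{tan}
Let $(U^l,\psi^l)$ be a smooth real solution of $\cP_0(U^l,\psi^l)=0$ on $[0,T]$ with the reflection symmetry. For small $\varepsilon$ there are admissible data, steady in the supersonic region, such that for every $N$
$$\cE_N(0)\le C_N\varepsilon\|(U^l,\psi^l)(0)\|_{C^N}+O(\varepsilon^2),$$
and whose solution satisfies $\|Z-\varepsilon Z^l\|_{L^2([0,T])}=O(\varepsilon^2)$. The constant $C_N$ is independent of $(U^l,\psi^l)$ and $T$.
\end{lemma}

\begin{proof}
Put $\psi^a=\varepsilon\psi^l$. Prescribe $U^a=\mathsf R\psi^a+\mathcal Q_2(\psi^a,\partial\psi^a)$ at $z=0$ and $U^a=\varepsilon U^l$ at $z=z_1$. The differential equation in \eqref{nl} then determines all $z$-derivatives of $U^a$ on both boundaries. They differ from those of $\varepsilon U^l$ by $\varepsilon^2$ times smooth functions of $(\varepsilon,t,y)$. By Borel's lemma they are the derivatives of a symmetric function $U^a=\varepsilon U^l+O(\varepsilon^2)$, with the error bounded in every $C^m$. The values of $(U^a,\psi^a)$ at $t=0$ are admissible data.

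By Proposition~\ref{loc}, the solution is $O(\varepsilon)$ in $C^1([0,T])$. So the difference $(U,\psi)-\varepsilon(U^l,\psi^l)$ has initial value $O(\varepsilon^2)$ in $C^2$, and $\cP_0$ applied to it is $O(\varepsilon^2)$. Subtract the initial value, extend by zero to $t<0$, mollify in $t$, and apply \eqref{KM}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}, 2)]
By Theorem~\ref{t2}, there is a zero $(\delta_*+i\omega,\eta)$ with $\eta\in\Gamma$ and largest real part $\delta_*>0$. Summing reflections of the mode and taking the real part, we get a symmetric linear solution with
$$\psi^l=e^{\delta_*t}\cos(\omega t)\cos(\eta_1y_1)\cos(\eta_2y_2).$$
Let $Z$ be the solution given by Lemma~\ref{tan}, and suppose that $\cE_{N_0}(t)<\varepsilon_1$ throughout its existence. If $\varepsilon_1$ is small, it is global, and the equations give $\|Z\|_{C^{k_0}}\le C\varepsilon_1$.

Put $Z^d=Z-\varepsilon Z^l$. By \eqref{nl},
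$$|\cP_Z(U^d,\psi^d)|\le C|Z|\big(|Z|+\varepsilon e^{\delta_*t}\big)\le C\varepsilon_1|Z^d|+C\varepsilon^2e^{2\delta_*t}.$$
In the boundary component only the entries $(\psi,\partial\psi)$ of $Z$ and $Z^d$ occur. On $[0,1]$ we have $Z^d=O(\varepsilon^2)$ in $L^2$. Cut off there, and apply the last assertion of Lemma~\ref{rob} with $\delta=3\delta_*/2$. For small $\varepsilon_1$ we obtain
$$\|e^{-\delta t}Z^d\|_{L^2([0,T])}\le C\varepsilon^2e^{(2\delta_*-\delta)T},\qquad T\ge1 .$$
Consequently $\|Z\|_{L^2(I_T)}\ge c_0\varepsilon e^{\delta_*T}-C\varepsilon^2e^{2\delta_*T}$, with constants independent of $\varepsilon$ and $\varepsilon_1$. Choose $T$ so that $\varepsilon e^{\delta_*T}=c_0/(2C)$. Then $\|Z\|_{L^2(I_T)}\ge c_0^2/(4C)$, a contradiction if $\varepsilon_1$ was chosen small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
Apply the assumed estimate to the data of Lemma~\ref{tan}, divide by $\varepsilon$, and let $\varepsilon\to0$. Every smooth real symmetric solution of $\cP_0(U,\psi)=0$ on $[0,T]$, $T\ge1$, then satisfies
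\begin{equation}\label{assumed}
\|U\|_{L^2([T/2,T])}\le CT^{1/2-k}\|(U,\psi)(0)\|_{C^N}.
\end{equation}
The same holds for a complex solution proportional to $e^{i\eta\cdot y}$ with $\eta_1\eta_2\ne0$. To see this, add its four reflections, which are orthogonal, and take real and imaginary parts.

Let $0<a<1/2$, and take $\phi,H$ from Theorem A.2. Put
$$U^q=e^{i\omega t+i\eta\cdot y+i\omega\int_0^zM^2}\,(i\zeta\phi,\ H,\ 0),\qquad \psi^q=0 .$$
By \eqref{ode}, $\cP_0(U^q,\psi^q)=(F,G)$ with $F=O(\Lambda^{-\infty})$ and $|G|\le C\Lambda^{-a/2}$. Let $T=c_2\Lambda^a$ with a small constant $c_2$. Let $\chi(t)$ equal $1$ on $[0,T]$, be supported in $[-1,T+1]$ and have derivatives bounded independently of $T$. Let $(U^\sharp,\psi^\sharp)$ be the forward solution with data $\chi(F,G)$. Estimate \eqref{wt} with $\delta=1/T$ gives, for large $\Lambda$,
$$\|U^\sharp\|_{L^2([0,T])}\le CT\Lambda^{-a/2}=Cc_2^{1/2}T^{1/2}.$$
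So, for small $c_2$, the pair $(U,\psi)=(U^q-U^\sharp,-\psi^\sharp)$ solves the homogeneous problem on $[0,T]$ and satisfies $\|U\|_{L^2([T/2,T])}\ge c_0T^{1/2}$.

Apply \eqref{KM} to tangential derivatives, and use the equation for normal derivatives. This shows that $\|(U,\psi)\|_{H^m([0,1])}\le C_m\Lambda^m$ for all $m$. In the two variables $(t,z)$ we have $\|f\|_{L^\infty}^2\le C\|f\|\|f\|_{H^2}$. Hence $\|(U,\psi)(0)\|_{C^N}\le C\Lambda^{N+1}$. Now \eqref{assumed} gives $1\le C\Lambda^{N+1-ak}$ along a sequence $\Lambda\to\infty$. Thus $k\le(N+1)/a$. Letting $a\to1/2$ completes the proof.
\end{proof}

\section*{Appendix}

Put $E=(1-\mu)\omega^2$, so that $q_0=(V-E)/\vartheta$. For $\ba=(\Lambda\phi,H)$ let
$$\Theta=x\vartheta|H|^2+(E-V)|\phi|^2 .$$
If $\ba'=\mathsf K_0\ba+f$, then
\begin{align}
\Theta'&=(x\vartheta)'|H|^2-V'|\phi|^2+O(|f||\ba|),\tag{A.1}\\
\re(\bar\phi H)'&=x|H|^2+q_0|\phi|^2+O(\Lambda^{-1}|f||\ba|).\tag{A.2}
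\end{align}

\begin{proof}[Proof of Theorem A.1]
We may assume that $\|f\|\le\|\ba\|$, since otherwise the claim is trivial. Put $L=|\eta|$ and
$$X=|\ba(0)|^2+|\ba(z_1)|^2+\|f\|\|\ba\|+\Lambda^{1/2}\|\phi\|^2 .$$
Let $h$ be a real function with $|h|\le C$ and $|h'|\le C\Lambda^{1/2}$, and let $m=h/\sqrt{x\vartheta}$. By (A.1) and (A.2),
\begin{equation}
\big(m\Theta+m'\vartheta\re(\bar\phi H)\big)'=2h'\sqrt{x\vartheta}\,|H|^2-mV'|\phi|^2+(m'\vartheta)'\re(\bar\phi H)+O(|f||\ba|).\tag{A.3}
\end{equation}

First let $L$ be large. With $z_*$ from Lemma~\ref{lV} and a large constant $K$, set
$$\tau=z-z_*,\qquad \ell=KL^{-1/2},\qquad \varrho=\sqrt{\tau^2+\ell^2},\qquad h=\tau+\tau/\varrho .$$
We take $L$ so large that $\ell\le z_1/4$. Then $h'=1+\ell^2\varrho^{-3}$, and Lemma~\ref{lV} gives $-mV'\ge c_0L^2\tau^2/\varrho$. The third term on the right of (A.3) is bounded by
$$h'\sqrt{x\vartheta}\,|H|^2+C\Big(\frac{(h'')^2}{h'}+h'\Big)|\phi|^2,\qquad\text{where}\qquad
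\frac{(h'')^2}{h'}\le\frac{9\ell^2\tau^2}{\varrho^7}\le\frac{9L^2}{K^4}\,\frac{\tau^2}\varrho .$$
Fix $K$ large and integrate (A.3). We obtain
$$\int_0^{z_1}\Big(h'|H|^2+L^2\frac{\tau^2}\varrho|\phi|^2\Big)dz\le CX .$$
In particular $\|H\|^2\le CX$, and
$$\int_{|\tau|\ge\ell}|\phi|^2\le\frac{CX}{L^2\ell},\qquad \int_{|\tau|\le2\ell}|\phi'|^2\le C\ell X+C\Lambda^{-2}\|f\|^2\le C\ell X .$$
The set $\{\ell\le|\tau|\le2\ell\}\cap[0,z_1]$ contains an interval of length $\ell$. By Poincar\'e's inequality,
$$L^2\|\phi\|^2\le C(\ell^{-1}+L^2\ell^3)X\le CL^{1/2}X .$$

For bounded $L$, take $h=z$ in (A.3). This gives $\|H\|^2\le CX$, and $L^2\|\phi\|^2\le CX$ is clear.

In both cases, integration of (A.2) gives $\omega^2\|\phi\|^2\le C(\|H\|^2+L^2\|\phi\|^2+X)$. Hence $\|\ba\|^2\le C\Lambda^{1/2}X$. The last term of $X$ contributes $C\Lambda\|\phi\|^2\le C\Lambda^{-1}\|\ba\|^2$, which is absorbed.
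\end{proof}

\begin{proof}[Proof of Theorem A.2]
Since $M(r_1)<M_*$, we have $g>0$ and $g'>0$ near $z_1$. Let $\eta_1=L$ be a large multiple of $\pi/l_1$. The possible values of $\eta_2/L$ have spacing $O(1/L)$. So we can choose $\eta\in\Gamma$ with $\eta_2^2=L^2g(z_1-d)$ and $d\simeq L^{-a}$. On $[z_1-d,z_1]$, formula \eqref{Vp} gives $-V'\simeq L^2(z-z_1+d)$. Hence
$$0\le-V'\le CL^2d,\qquad V(z)-V(z_1)\simeq L^2d\,(z_1-z).$$
Put $\ell=(L^2d)^{-1/3}$. Since $a<1/2$, the ratio $d/\ell=(Ld^2)^{2/3}$ tends to infinity.

Let $E$ be the first Dirichlet eigenvalue on $[z_1-d,z_1]$ of
$$-(\phi'/x)'+V\phi/\vartheta=E\phi/\vartheta ,$$
with eigenfunction normalized by $\|\phi\|=1$. A test function supported in $[z_1-\ell,z_1]$ shows that $0\le E-V(z_1)\le C\ell^{-2}$. It follows that $\|\phi'\|^2\le C\ell^{-2}$. Define $\omega=(E/(1-\mu))^{1/2}$, so that $\Lambda\simeq L$.

For $z\le z_1-d/4$ we have $q_0\ge c_0L^2d^2$, because $L^2d^2=\ell^{-2}d/\ell\gg\ell^{-2}$. By the maximum principle, $|\phi|\le CLe^{-c_0Ld^2}=O(L^{-\infty})$ on $[z_1-d,z_1-d/2]$. By the equation, all derivatives of $\phi$ are $O(L^{-\infty})$ there as well. Integrating (A.1) over $[z_1-d,z_1]$ gives
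$$|H(z_1)|^2\le C(\ell^{-2}+L^2d)\le CL^{2-a}.$$
Finally, cut off $\phi$ smoothly within $[z_1-d,z_1-d/2]$, extend it by zero, and divide by $\Lambda$. The resulting function has all the stated properties.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BS} S. Benzoni-Gavage, D. Serre, \emph{Multidimensional Hyperbolic Partial Differential Equations}, Oxford University Press, 2007.
\bibitem{BB} P. J. K. Bruce, H. Babinsky, Unsteady shock wave dynamics, J. Fluid Mech. 603 (2008), 463--473.
\bibitem{CF} R. Courant, K. O. Friedrichs, \emph{Supersonic Flow and Shock Waves}, Interscience, 1948.
\bibitem{DHRT} M. Dafermos, G. Holzegel, I. Rodnianski, M. Taylor, Quasilinear wave equations on asymptotically flat spacetimes with applications to Kerr black holes, arXiv:2212.14093.
\bibitem{DZ} B. Duan, Y. Zhou, Dynamical stability of transonic shock solutions to non-isentropic Euler equations, Commun. Math. Res. 41 (2025), 250--270.
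\bibitem{FHXX} B. Fang, F. Huang, W. Xiang, F. Xiao, Persistence of the steady planar normal shock structure in 3-D unsteady potential flows, arXiv:2108.09207.
\bibitem{Fo} T. Foglizzo, P. Galletti, L. Scheck, H.-Th. Janka, Instability of a stalled accretion shock: evidence for the advective-acoustic cycle, Astrophys. J. 654 (2007), 1006--1021.
\bibitem{GS} Y. Guo, W. A. Strauss, Instability of periodic BGK equilibria, Comm. Pure Appl. Math. 48 (1995), 861--894.
\bibitem{Kr} H.-O. Kreiss, Initial boundary value problems for hyperbolic systems, Comm. Pure Appl. Math. 23 (1970), 277--298.
\bibitem{LXY} J. Li, Z. Xin, H. Yin, Transonic shocks for the full compressible Euler system in a general two-dimensional de Laval nozzle, Arch. Ration. Mech. Anal. 207 (2013), 533--581.
\bibitem{Liu} T.-P. Liu, Nonlinear stability and instability of transonic flows through a nozzle, Comm. Math. Phys. 83 (1982), 243--260.
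\bibitem{Ma} A. Majda, The stability of multidimensional shock fronts; The existence of multidimensional shock fronts, Mem. Amer. Math. Soc., nos. 275 and 281, 1983.
\bibitem{MMTT} J. Marzuola, J. Metcalfe, D. Tataru, M. Tohaneanu, Strichartz estimates on Schwarzschild black hole backgrounds, Comm. Math. Phys. 293 (2010), 37--83.
\bibitem{Me} G. M\'etivier, Stability of multidimensional shocks, in \emph{Advances in the Theory of Shock Waves}, Birkh\"auser, 2001, 25--103.
\bibitem{OS} M. Ohnawa, M. Suzuki, Asymptotic stability of transonic steady nozzle flows, arXiv:2610.33951.
\bibitem{QWYZ} P. Qu, J. Wang, H. Yu, X. Zhang, On the well-posedness of periodic strong transonic shocks in divergent nozzles, arXiv:2608.27852.
\bibitem{RXX} J. Rauch, C. Xie, Z. Xin, Global stability of steady transonic Euler shocks in quasi-one-dimensional nozzles, J. Math. Pures Appl. 99 (2013), 395--408.
\bibitem{WX} S. Weng, Z. Xin, Existence and stability of cylindrical transonic shock solutions under three dimensional perturbations, arXiv:2304.02429.
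\bibitem{XY} Z. Xin, H. Yin, The transonic shock in a nozzle, 2-D and 3-D complete Euler systems, J. Differential Equations 245 (2008), 1014--1085.
\bibitem{ZQY} X. Zhang, P. Qu, H. Yu, Time-periodic transonic shock solution in divergent nozzles, arXiv:2501.15212.
\end{thebibliography}
\end{document}
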